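\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Conj}[The]{Conjecture}
\newtheorem{Question}[The]{Question}
\newtheorem{Def}[The]{Definition}
\newtheorem{Claim}[The]{Claim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\pf}{\noindent{\it Proof.} }

\begin{document}

\begin{center}
{\Large\bf Plurisubharmonic Functions and Subexponential Growth on Coverings and Leaves of K\"ahler Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We prove that every infinite Galois covering of a compact K\"ahler manifold carries a non-constant plurisubharmonic function, and that it carries a {\it bounded} one as soon as the deck group has exponential growth. Nothing else is assumed about the group. The second statement comes from an inequality, with optimal exponent, between the growth of the group and the decay of an extremal function. It implies that a compact K\"ahler manifold connected by chains of entire curves has a fundamental group of subexponential growth, which is a step towards a conjecture of Campana. In the second part of the paper, we show that a compact lamination of a K\"ahler manifold whose leaves are uniformised by $\C^k$ always carries an Ahlfors current, with no growth assumption. The results on bounded functions and on laminations both fail for balanced manifolds.}

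\section{Introduction}

We study how the function theory of a complete K\"ahler manifold constrains its volume growth. A related argument is the one by which Marouani and Popovici [MP21] showed that a balanced hyperbolic manifold receives no non-degenerate map of subexponential growth from $\C^{n-1}$. They apply Stokes's theorem to the top power of the pulled-back metric and convert control on a primitive of this power into control on the growth of volumes. Subexponential growth is a hypothesis in their work, and their example $SL(2,\,\C)$ shows that it has to be. We too apply Stokes's theorem to a top power, that of a well-chosen positive current. In the K\"ahler case, subexponential growth then becomes a {\it conclusion}.

We write ``psh'' for ``plurisubharmonic''. A connected complex manifold is called {\bf Liouville} if every bounded psh function on it is constant.

\vspace{2ex}

{\bf (I)}\, Let $(X,\,\omega)$ be a connected compact K\"ahler manifold with $\dim_\C X=n$. Let $M\to X$ be a connected Galois covering with deck group $\Gamma$. The lift of $\omega$ to $M$ is still denoted by $\omega$.

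\vspace{1ex}

(a)\, The Shafarevich conjecture predicted that the universal cover of a projective manifold is holomorphically convex. This holds when $\pi_1(X)$ is linear ([EKPR12], and [CCE15] in the K\"ahler case; see the survey [Den25]), but a counterexample to the general statement has recently been given in [OAI26a]. The counterexample leaves untouched the following basic consequence of the conjecture.

\begin{Question}\label{Q:psh} If $\pi_1(X)$ is infinite, does the universal cover of $X$ carry a non-constant psh function? When does it carry a bounded one?
\end{Question}

Besides the linear case, the first question has a positive answer when $\pi_1(X)$ does not have Kazhdan's property (T), since Mok [Mok95] and Korevaar--Schoen [KS97] then produce equivariant pluriharmonic maps to Hilbert spaces. We know of no earlier result that covers arbitrary groups. The second question has a Riemannian model. Non-amenable coverings carry non-constant bounded harmonic functions [LS84], and coverings of exponential growth carry non-constant positive ones [Pol21]. When $n\geq 2$, these functions have no reason to be psh.

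Our answer holds for all Galois coverings.

\begin{The}\label{The:psh} (i)\, If $\Gamma$ is {\bf infinite}, $M$ carries a non-constant psh function $v$ such that $v\leq C\,(1+\mbox{\rm dist}(x_0,\,\cdot))$ for some constant $C$ and some $x_0\in M$.

\vspace{1ex}

(ii)\, If $\Gamma$ has {\bf exponential growth}, $M$ carries a non-constant {\bf bounded} psh function.

\vspace{1ex}

(iii)\, If $\Gamma$ is {\bf non-elementary word-hyperbolic}, $M$ carries a bounded psh function $v<0$ that lies in $L^p(M,\,\omega^n)$ for every $p>2n$. In particular, $\{v<-\varepsilon\}$ has finite volume for every $\varepsilon>0$.
\end{The}

Parts (ii) and (iii) come from a single inequality. Given a non-empty open subset $B\Subset M$, consider its relative extremal function
\begin{equation}\label{eqn:vB}
v_B:=\sup\{v \mbox{ psh on } M\,\mid\, v\leq 0 \mbox{ on } M,\ v\leq -1 \mbox{ on } B\}.
\end{equation}
Since $B$ is open, the upper semicontinuous regularisation of $v_B$ is one of the competitors, so $v_B$ is psh. We have $-1\leq v_B<0$ by the maximum principle. Put
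$$\mu(\gamma):=-\max\limits_{\gamma\overline{B}}v_B\in(0,\,1], \qquad \gamma\in\Gamma.$$
For a non-empty finite set $S\subset\Gamma$, let $S^k$ be the set of products of $k$ elements of $S$ and let $g(S):=\lim_k|S^k|^{1/k}$.

\begin{The}\label{The:inequality} For every $B$ and every $S$ as above, we have
$$g(S)\leq\Big(\min\limits_{s\in S}\mu(s)\Big)^{-n}.$$
\end{The}

Ball quotients show that the exponent $n$ cannot be lowered (see \S\ref{subsection:examples-coverings}).

\vspace{1ex}

(b)\, We call $X$ {\bf $\C$-connected} if almost every point of $X$ can be joined to one fixed point by a finite chain of entire curves. This holds, in particular, if any two general points can be so joined. Campana ([Cam04], [Cam11]) conjectured that the manifolds with the latter property are exactly the {\it special} ones, and that special manifolds have virtually abelian fundamental groups. Together, these statements predict the following.

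\begin{Conj}[Campana]\label{Conj:Campana} If any two general points of a compact K\"ahler manifold $X$ are joined by a chain of entire curves, then $\pi_1(X)$ is {\bf virtually abelian}.
\end{Conj}

The abelianity conjecture for special manifolds is proved in the preprint [OAI26b]. This does not give Conjecture \ref{Conj:Campana}, because the passage from entire curves to specialness is a problem of Green--Griffiths--Lang type. For {\it linear} representations of $\pi_1(X)$, Yamanoi [Yam10] obtained the expected conclusion when $X$ is projective and contains a Zariski dense entire curve. Without any linearity assumption, we get

\begin{Cor}\label{Cor:C-connected} The fundamental group of a {\bf $\C$-connected} compact K\"ahler manifold has {\bf subexponential growth}. In particular, it is amenable and has no free subgroup of rank two.
\end{Cor}

This falls short of Conjecture \ref{Conj:Campana}: we do not rule out groups of intermediate growth. Nor does Theorem \ref{The:psh} produce {\it holomorphic} functions.

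\vspace{2ex}

{\bf (II)}\, By Ahlfors's length-area argument, every entire curve in a compact complex manifold gives rise to a closed positive current. For maps from $\C^k$ with $k\geq 2$, de Th\'elin [dTh10] and Burns--Sibony [BS12] construct such currents under growth conditions on the map. The definition of subexponential growth in [MP21] contains a condition of the same type. We show that no such condition is needed for laminations of K\"ahler manifolds.

\begin{The}\label{The:laminations} Let ${\cal L}$ be a compact lamination by $k$-dimensional complex leaves in a {\bf K\"ahler} manifold. Suppose that the universal cover of every leaf is {\bf Liouville} (for example, biholomorphic to $\C^k$). Then:

\vspace{1ex}

(i)\, the universal cover of every leaf has {\bf subexponential volume growth};

\vspace{1ex}

(ii)\, the closure of every leaf supports a non-zero {\bf closed positive current} of bidimension $(k,\,k)$ directed by ${\cal L}$.
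\end{The}

Neither the K\"ahler assumption nor the lamination assumption can simply be dropped (see \S\ref{subsection:examples-laminations}).

\vspace{2ex}

All these results rest on the volume estimate of \S\ref{section:envelopes}, whose ingredients are the envelopes and the comparison principle of Bedford and Taylor [BT82]. The idea that an infinite covering has room for sections or currents of arbitrarily large local size appears in the work of Napier--Ramachandran [NR98] and Dingoyan [Din01] on pseudoconcavity. What we add is to play a {\it polynomial} bound on the mass against a {\it multiplicative} Harnack inequality. The passage from subexponential growth to closed currents is due to Plante [Pla75].

\section{Envelopes and their volume}\label{section:envelopes}

In this section, $(M,\,\omega)$ is any connected complete K\"ahler manifold with bounded sectional curvature and $\dim_\C M=n$. We fix a non-empty open subset $B\Subset M$ and define $v_B$ by (\ref{eqn:vB}).

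We put $dd^c=i\partial\bar\partial$ and $\Vol(E)=\int_E\omega^n$. A function $w$ is {\it $\omega$-psh} if $w+\varphi$ is psh for every local potential $\varphi$ of $\omega$. We refer to [GZ17] for the standard facts of pluripotential theory.

\subsection{The envelopes}

\begin{Def} For $T>0$, let ${\cal F}_T$ be the set of $\omega$-psh functions $w$ such that $w\leq 0$ on $M$ and $w\leq -T$ on $B$. The {\bf envelope of depth $T$} is
$$u_T:=\sup\{w\,\mid\,w\in{\cal F}_T\}.$$
We put $\omega_T:=\omega+dd^cu_T$.
\end{Def}

\begin{Lem}\label{Lem:envelope} (i)\, We have $u_T\in{\cal F}_T$ and $-T\leq u_T\leq 0$. Moreover, $u_T$ has compact support.

\vspace{1ex}

(ii)\, The measure $\omega_T^n$ vanishes on the open set $\{u_T<0\}\setminus\overline{B}$.

\vspace{1ex}

(iii)\, As $T$ increases to $+\infty$, the functions $u_T/T$ decrease to $v_B$.
\end{Lem}

\pf (i)\, Since the curvature is bounded, there is a smooth proper function $\rho\geq 0$ on $M$ with bounded gradient and bounded Hessian [Tam10]. Let $\eta:\R\to[0,\,1]$ be smooth, equal to $1$ on $(-\infty,\,1]$ and to $0$ on $[2,\,+\infty)$. For $R\geq 1$, the function $\psi:=-T\,\eta(\rho/R)$ has compact support and satisfies $|dd^c\psi|_\omega\leq CT/R$. Hence $\psi\in{\cal F}_T$ when $R$ is large, so $\psi\leq u_T\leq 0$.

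The upper semicontinuous regularisation of $u_T$ is $\omega$-psh. It belongs to ${\cal F}_T$ because $B$ is open, so it equals $u_T$.

\vspace{1ex}

(ii)\, Let $x\in\{u_T<0\}\setminus\overline{B}$ and let $\varphi$ be a potential of $\omega$ near $x$. By upper semicontinuity, there is a small coordinate ball $U\ni x$, whose closure avoids $\overline{B}$, such that
$$\max\limits_{\overline{U}}(u_T+\varphi)<\min\limits_{\overline{U}}\varphi.$$
By balayage [BT82, Proposition 9.1], there is a psh function $h\geq u_T+\varphi$ near $\overline{U}$ that equals $u_T+\varphi$ outside $U$ and satisfies $(dd^ch)^n=0$ in $U$. The maximum principle gives $h-\varphi\leq 0$ on $U$. Thus $h-\varphi$, extended by $u_T$, belongs to ${\cal F}_T$. It follows that $h=u_T+\varphi$, so $\omega_T^n=0$ on $U$.

\vspace{1ex}

(iii)\, If $T'\geq T$, then $(T/T')\,u_{T'}\in{\cal F}_T$, so $u_{T'}/T'\leq u_T/T$. The decreasing limit $v$ takes values in $[-1,\,0]$ and equals $-1$ on $B$. It is $(\omega/T)$-psh for every $T$, hence psh. Therefore $v\leq v_B$. Conversely, $Tv_B\in{\cal F}_T$, so $v_B\leq u_T/T$ for every $T$. \hfill $\qed$

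\subsection{The volume estimate}

This is the only place where the closedness of $\omega$ is used in an essential way.

\begin{Prop}\label{Prop:volume} Let $B'$ be an open set with $B\Subset B'\Subset M$. There is a constant $C$, independent of $T$, such that
\begin{equation}\label{eqn:volume}
\Vol(\{u_T<0\})\leq C\,\big(1+\osc_{B'}u_T\big)^n\leq C\,(1+T)^n, \qquad T>0.
\end{equation}
\end{Prop}

\pf We first control $\omega_T^n$ on the set where $u_T$ vanishes.

\begin{Claim}\label{Claim:contact} We have ${\bf 1}_{\{u_T=0\}}\,\omega_T^n\leq\omega^n$.
\end{Claim}

\noindent{\it Proof of Claim.} Put $w_\varepsilon:=\max(u_T,\,-\varepsilon)$ for $\varepsilon>0$. By the locality of the Monge-Amp\`ere operator in the plurifine topology [BT87], the measures $(\omega+dd^cw_\varepsilon)^n$ and $\omega_T^n$ agree on $\{u_T>-\varepsilon\}$. Hence
$$(\omega+dd^cw_\varepsilon)^n\geq{\bf 1}_{\{u_T=0\}}\,\omega_T^n.$$
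As $\varepsilon\to 0$, $w_\varepsilon$ tends to $0$ uniformly, so the left-hand side converges weakly to $\omega^n$. \hfill $\qed$

\vspace{2ex}

\noindent{\it End of proof of Proposition \ref{Prop:volume}.} Let $U\Subset M$ be an open set containing the support of $u_T$.

\vspace{1ex}

$\bullet$ On the one hand, since $d\omega=0$, we have
$$\omega_T^n-\omega^n=dd^c\bigg(u_T\sum\limits_{j=0}^{n-1}\omega_T^j\wedge\omega^{n-1-j}\bigg).$$
The current in parentheses has compact support in $U$. Stokes's theorem gives $\int_U\omega^n=\int_U\omega_T^n$.

\vspace{1ex}

$\bullet$ On the other hand, Lemma \ref{Lem:envelope} (ii) and Claim \ref{Claim:contact} give
$$\int\limits_U\omega_T^n\leq\int\limits_{\overline{B}}\omega_T^n+\int\limits_{U\cap\{u_T=0\}}\omega^n.$$

Putting these together, we get $\Vol(\{u_T<0\})\leq\int_{\overline{B}}\omega_T^n$. Now cover $\overline{B}$ by finitely many coordinate balls that are relatively compact in larger coordinate balls contained in $B'$. The Chern-Levine-Nirenberg inequality on these balls bounds the last integral by $C\,(1+\osc_{B'}u_T)^n$. Finally, $\osc_{B'}u_T\leq T$ by Lemma \ref{Lem:envelope} (i). \hfill $\qed$

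\section{Galois coverings}\label{section:coverings}

We return to the setting of (I) in the introduction. The manifold $(M,\,\omega)$ is complete with bounded curvature, and $\Gamma$ acts on it by holomorphic isometries. Only finitely many translates $\gamma B$ meet $B$, so there is a constant $c>0$ such that
\begin{equation}\label{eqn:overlap}
\Vol\Big(\bigcup\limits_{\gamma\in E}\gamma B\Big)\geq c\,|E| \qquad\mbox{for every finite set } E\subset\Gamma.
\end{equation}

\subsection{The growth inequality}

The next lemma transfers the Harnack inequality encoded in $\mu$ from psh functions to very negative $\omega$-psh functions.

\begin{Lem}\label{Lem:Harnack} Let $S\subset\Gamma$ be finite and let $0<\lambda<\min_{s\in S}\mu(s)$. There exists $T_0>0$ with the following property. If $w\leq 0$ is $\omega$-psh on $M$, if $\gamma\in\Gamma$ and if $T\geq T_0$, then
$$w\leq -T \ \mbox{ on } \gamma B \quad\implies\quad w\leq -\lambda T \ \mbox{ on } \gamma sB \ \mbox{ for every } s\in S.$$
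\end{Lem}

\pf Let $K:=\bigcup_{s\in S}s\overline{B}$. The sets $K\cap\{u_T/T\geq -\lambda\}$ are compact. By Lemma \ref{Lem:envelope} (iii), they decrease as $T$ increases, and their intersection is $K\cap\{v_B\geq -\lambda\}=\emptyset$. So there exists $T_0$ such that $u_T\leq -\lambda T$ on $K$ for all $T\geq T_0$.

If $w\leq -T$ on $\gamma B$, then $w\circ\gamma\in{\cal F}_T$. Hence $w\circ\gamma\leq u_T\leq -\lambda T$ on $K$. \hfill $\qed$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:inequality}.} Let $\lambda$ and $T_0$ be as in Lemma \ref{Lem:Harnack}, and note that $\lambda<1$. Fix $k\geq 1$ and put $T:=T_0\,\lambda^{-k}$. We have $u_T\leq -T$ on $B$, and $\lambda^jT\geq T_0$ for $0\leq j\leq k$. Applying Lemma \ref{Lem:Harnack} $k$ times, we get
$$u_T\leq -\lambda^kT=-T_0<0 \quad\mbox{on } \gamma B \quad\mbox{for every } \gamma\in S^k.$$
From (\ref{eqn:overlap}) and (\ref{eqn:volume}), we infer that
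$$c\,|S^k|\leq\Vol(\{u_T<0\})\leq C\,(1+T_0\,\lambda^{-k})^n.$$
Taking $k$-th roots and letting $k\to +\infty$ gives $g(S)\leq\lambda^{-n}$. It remains to let $\lambda$ increase to $\min_{s\in S}\mu(s)$. \hfill $\qed$

\subsection{Existence of psh functions}

We now choose $B$ so large that its translates cover $M$. We also fix a finite symmetric generating set $S_0\ni 1$ of $\Gamma$, with word length $|\cdot|$.

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:psh} (ii).} If $v_B$ were constant, it would equal $-1$. We would then have $\mu\equiv 1$, and Theorem \ref{The:inequality} would give $g(S_0)=1$. This contradicts the exponential growth of $\Gamma$. \hfill $\qed$

\vspace{2ex}

For (i), we rescale the envelopes at the place where they vary fastest, in the spirit of Brody's reparametrisation lemma.

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:psh} (i).} Put
$$a_T(\gamma):=\sup\limits_{\gamma B}u_T \qquad\mbox{and}\qquad D_T:=\max\limits_{\gamma\in\Gamma,\ s\in S_0}|a_T(\gamma s)-a_T(\gamma)|.$$
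The maximum exists because $a_T$ vanishes outside a finite set.

\begin{Claim}\label{Claim:unbounded} The numbers $D_T$, $T>0$, are unbounded.
\end{Claim}

\noindent{\it Proof of Claim.} Suppose that $D_T\leq D$ for all $T$, with $D>0$. Since $a_T(1)=-T$, we have
$$-T\leq u_T\leq -T+D\,|\gamma| \quad\mbox{on } \gamma B.$$
The set $B'$ of Proposition \ref{Prop:volume} is covered by finitely many translates of $B$, so $\osc_{B'}u_T$ is bounded independently of $T$. By (\ref{eqn:volume}), so is $\Vol(\{u_T<0\})$. However, $\{u_T<0\}$ contains $\gamma B$ whenever $|\gamma|<T/D$. As $\Gamma$ is infinite, this contradicts (\ref{eqn:overlap}) for large $T$. \hfill $\qed$

\vspace{2ex}

\noindent{\it End of proof of Theorem \ref{The:psh} (i).} Choose $T_j$ such that $D_j:=D_{T_j}\to +\infty$. Let $(\gamma_j,\,s_j)$ realise the maximum defining $D_j$. After extracting a subsequence, we may assume that $s_j=s$ is independent of $j$. The functions
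$$w_j:=\frac{u_{T_j}\circ\gamma_j-a_{T_j}(\gamma_j)}{D_j}$$
are $(\omega/D_j)$-psh and satisfy
\begin{equation}\label{eqn:normalisation}
\sup\limits_Bw_j=0, \qquad \Big|\sup\limits_{sB}w_j\Big|=1, \qquad w_j\leq|\gamma| \ \mbox{ on } \gamma B \ \mbox{ for all }\gamma\in\Gamma.
\end{equation}
They are locally uniformly bounded above and do not tend to $-\infty$ uniformly on $\overline{B}$. Hence a subsequence converges in $L^1_{loc}$ to a psh function $v$, with $v\leq|\gamma|$ on $\gamma B$. Since $\Gamma$ acts cocompactly, this is the required growth bound.

Suppose that $v$ equals a constant $b$. For every $\gamma$, Hartogs's lemma gives $\limsup_j\sup_{\gamma B}w_j\leq b$, while the $L^1_{loc}$ convergence gives $\liminf_j\sup_{\gamma B}w_j\geq b$. Taking $\gamma=1$ and $\gamma=s$, we contradict (\ref{eqn:normalisation}). \hfill $\qed$

\vspace{2ex}

For (iii), we need the following result on product sets.

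\begin{The}[{[DS20, Theorem 1.1]}]\label{The:DS} For every word-hyperbolic group $\Gamma$, there exists $\alpha>0$ such that
$$|S^k|\geq(\alpha\,|S|)^{\lfloor(k+1)/2\rfloor}$$
for all $k\geq 1$ and all finite sets $S\subset\Gamma$ that are not contained in a virtually cyclic subgroup.
\end{The}

\noindent{\it Proof of Theorem \ref{The:psh} (iii).} Put $A_\varepsilon:=\{\gamma\in\Gamma\,\mid\,\mu(\gamma)\geq\varepsilon\}$. For small $\varepsilon>0$, we have $S_0\subset A_\varepsilon$. If $S$ is any finite set with $S_0\subset S\subset A_\varepsilon$, Theorems \ref{The:DS} and \ref{The:inequality} give
$$(\alpha\,|S|)^{1/2}\leq g(S)\leq\varepsilon^{-n}.$$
Therefore $|A_\varepsilon|\leq\alpha^{-1}\varepsilon^{-2n}$, so $\sum_\gamma\mu(\gamma)^p<+\infty$ for every $p>2n$.

The functions $(v_B\circ\gamma)/\mu(\gamma)$ are psh and negative on $M$, and their maximum on $\overline{B}$ is $-1$. Such functions form a bounded subset of $L^p_{loc}(M)$ [GZ17, Chapter 1]. Consequently,
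$$\int\limits_M|v_B|^p\,\omega^n\leq\sum\limits_{\gamma\in\Gamma}\int\limits_{\gamma B}|v_B|^p\,\omega^n\leq C_p\sum\limits_{\gamma\in\Gamma}\mu(\gamma)^p<+\infty.$$
We take $v=v_B$. \hfill $\qed$

\subsection{$\C$-connected manifolds}

\noindent{\it Proof of Corollary \ref{Cor:C-connected}.} Let $\pi:\widetilde{X}\to X$ be the universal cover. By Theorem \ref{The:psh} (ii), it suffices to show that $\widetilde{X}$ is Liouville.

Let $v$ be a bounded psh function on $\widetilde{X}$. It is constant along every entire curve. Let $x_0\in X$ be a point to which almost every point of $X$ is joined by a chain of entire curves. Such a chain can be lifted to $\widetilde{X}$, starting from any lift of its origin. Hence, for almost every $y\in\widetilde{X}$, the value $v(y)$ lies in the countable set $v(\pi^{-1}(x_0))$.

Now, $v\in W^{1,\,1}_{loc}$, and the gradient of a Sobolev function vanishes almost everywhere on each of its level sets. Thus $dv=0$ almost everywhere. So $v$ is constant almost everywhere, hence everywhere since it is psh. \hfill $\qed$

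\subsection{Examples}\label{subsection:examples-coverings}

(I)\, {\bf Ball quotients.} Let $M$ be the unit ball of $\C^n$, with its invariant distance $d$ normalised by $\tanh d(0,\,z)=|z|$. Let $B=\{|z|<r\}$ with $0<r<1$. Then $v_B=\max(-1,\,\log|z|/|\log r|)$, so $\mu(\gamma)$ is comparable to $e^{-2d(0,\,\gamma 0)}$.

The set $S_R:=\{\gamma\,\mid\,d(0,\,\gamma 0)\leq R\}$ has cardinality comparable to $e^{2nR}$. Moreover, $S_R^k\supset S_{k(R-b)}$ for a constant $b$ that depends only on $X$. Hence $g(S_R)\geq c\,(\min_{S_R}\mu)^{-n}$ for large $R$, with $c>0$ independent of $R$. The exponent in Theorem \ref{The:inequality} is therefore optimal.

\vspace{2ex}

(II)\, {\bf Balanced hyperbolic manifolds.} Recall from [MP21] that $X$ is {\it balanced hyperbolic} if it has a balanced metric $\omega_0$ such that $\omega_0^{n-1}=d\Xi$ on $\widetilde{X}$ with $\Xi$ bounded. Suppose that $X$ also has a K\"ahler metric $\omega$. Then the volume form $\omega_0^{n-1}\wedge\omega=d(\Xi\wedge\omega)$ has a bounded primitive. By the argument of [MP21], recalled in the proof of Corollary \ref{Cor:d-bounded} below, $\widetilde{X}$ has exponential growth. So $\widetilde{X}$ carries a non-constant bounded psh function.

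This fails without the K\"ahler metric. Let $G=SL(2,\,\C)$ and let $\Gamma\subset G$ be a cocompact lattice. The manifold $\Gamma\backslash G$ is balanced hyperbolic [MP21, \S 2.3] and $\Gamma$ has exponential growth. However, $G$ is generated by its complex one-parameter subgroups, so $G$ is Liouville and $\Gamma\backslash G$ is $\C$-connected. Thus, Theorem \ref{The:psh} (ii) and Corollary \ref{Cor:C-connected} do not extend to balanced manifolds.

\vspace{2ex}

(III)\, {\bf Curves.} When $n=1$, being Liouville amounts to being recurrent. By a theorem of Varopoulos (see [VSC92]), this happens exactly when $\Gamma$ is virtually $\Z^r$ with $r\leq 2$. In particular, the converse of Theorem \ref{The:psh} (ii) is false. This suggests the following question, a positive answer to which would settle Conjecture \ref{Conj:Campana}.

\begin{Question} If $M$ is Liouville, is $\Gamma$ virtually abelian of rank at most $2n$?
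\end{Question}

\section{Ahlfors currents of higher dimension}

Let $(X,\,\omega)$ be a K\"ahler manifold. By a {\it compact lamination} with $k$-dimensional leaves we mean a compact set ${\cal L}\subset X$ covered by finitely many compatible flow boxes. A flow box is a homeomorphism from the product of a ball of $\C^k$ and a transversal onto an open subset of ${\cal L}$, which is a holomorphic embedding in the first variable. Non-singular holomorphic foliations of compact K\"ahler manifolds are examples.

For a leaf $L$, we denote by $\pi:\widetilde{L}\to L\subset X$ its universal cover, endowed with the K\"ahler metric induced by $\omega$. We write $D(x,\,r)$ for the open balls of $\widetilde{L}$. By the Cauchy estimates, the plaques vary continuously in the $C^\infty$ topology. This has three standard consequences (see [CC00, Chapter 11] for foliated spaces).

\vspace{1ex}

(a)\, Every $\widetilde{L}$ is complete and has bounded curvature.

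\vspace{1ex}

(b)\, There is a constant $C$, depending only on ${\cal L}$ and $\omega$, such that every $\varepsilon\omega$-psh function $h\geq 0$ on a manifold $\widetilde{L}$ satisfies
\begin{equation}\label{eqn:mean-value}
\sup\limits_{D(x,\,2)}h\leq C\,\bigg(\varepsilon+\int\limits_{D(x,\,3)}h\,\omega^k\bigg), \qquad x\in\widetilde{L}.
\end{equation}
This is the mean value inequality in the plaques.

\vspace{1ex}

(c)\, Let $x_j\in\widetilde{L}_j$ and $x\in\widetilde{L}$ be such that $\pi(x_j)\to\pi(x)$. After extracting a subsequence, there are open sets $U_j\ni x$ exhausting $\widetilde{L}$ and local diffeomorphisms $\phi_j:U_j\to\widetilde{L}_j$ with $\phi_j(x)=x_j$. The complex structures $J_j$ and the metrics $\omega_j$ pulled back by $\phi_j$ converge in $C^\infty_{loc}$ to those of $\widetilde{L}$. This is Reeb's stability argument. The maps $\phi_j$ are obtained by following nearby plaques along paths, and they are single-valued because $\widetilde{L}$ is simply connected.

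\subsection{A uniform Harnack inequality}

The compactness of ${\cal L}$ now plays the part that the deck group played in Lemma \ref{Lem:Harnack}.

\begin{Lem}\label{Lem:Harnack-leaves} Suppose that every $\widetilde{L}$ is Liouville and let $0<\lambda<1$. There exists $T_0>0$ such that, for every leaf $L$, every $x\in\widetilde{L}$, every $T\geq T_0$ and every $\omega$-psh function $w\leq 0$ on $\widetilde{L}$,
$$w\leq -T \ \mbox{ on } D(x,\,1) \quad\implies\quad w\leq -\lambda T \ \mbox{ on } D(x,\,2).$$
\end{Lem}

\pf Suppose that the implication fails for some $x_j\in\widetilde{L}_j$, some $w_j$ and some $T_j\to +\infty$. The functions
$$h_j:=1+\max(w_j/T_j,\,-1)$$
are $(\omega/T_j)$-psh and take values in $[0,\,1]$. They satisfy
\begin{equation}\label{eqn:hj}
h_j=0 \ \mbox{ on } D(x_j,\,1) \qquad\mbox{and}\qquad \sup\limits_{D(x_j,\,2)}h_j\geq 1-\lambda.
\end{equation}
Since ${\cal L}$ is compact, we may assume that we are in the situation of (c). We may also assume that $h_j\circ\phi_j$ converges weakly, on every compact subset of $\widetilde{L}$, to a function $h$ with $0\leq h\leq 1$.

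Let $\chi\geq 0$ be a test function and let $\beta$ be a Hermitian metric on $\widetilde{L}$. Let $\beta_j$ be the $(1,\,1)$-part of $\beta$ for $J_j$. It is positive on the support of $\chi$ for large $j$, so
$$\int(h_j\circ\phi_j)\,dd^c_{J_j}(\chi\,\beta_j^{k-1})\geq -\frac{1}{T_j}\int\chi\,\omega_j\wedge\beta_j^{k-1}.$$
In the limit, we get $\int h\,dd^c(\chi\,\beta^{k-1})\geq 0$. Hence $h$ agrees almost everywhere with a bounded psh function. This function vanishes on $D(x,\,1/2)$ by (\ref{eqn:hj}), so it vanishes identically because $\widetilde{L}$ is Liouville. Therefore
$$\int\limits_{D(x,\,4)}(h_j\circ\phi_j)\,\omega_j^k\longrightarrow 0.$$

For large $j$, every path of length $<3$ starting at $x_j$ lifts through $\phi_j$ to a path of length $<4$ starting at $x$. Thus $\phi_j(D(x,\,4))\supset D(x_j,\,3)$. Since $h_j\geq 0$, we get $\int_{D(x_j,\,3)}h_j\,\omega^k\to 0$. By (\ref{eqn:mean-value}), $\sup_{D(x_j,\,2)}h_j$ tends to $0$, which contradicts (\ref{eqn:hj}). \hfill $\qed$

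\subsection{Construction of the currents}

\noindent{\it Proof of Theorem \ref{The:laminations}.} Fix a leaf $L$ and a point $x_0\in\widetilde{L}$. Put $V(r):=\int_{D(x_0,\,r)}\omega^k$.

\vspace{1ex}

(i)\, Thanks to (a), we may apply \S\ref{section:envelopes} to $M=\widetilde{L}$ and $B=D(x_0,\,1)$. Let $\lambda$ and $T_0$ be as in Lemma \ref{Lem:Harnack-leaves}. Fix an integer $m\geq 1$ and put $T:=T_0\,\lambda^{-m}$. We claim that
$$u_T\leq -\lambda^jT \quad\mbox{on } D(x_0,\,j+1), \qquad 0\leq j\leq m.$$
This holds for $j=0$. If it holds for some $j<m$, then $u_T\leq -\lambda^jT$ on $D(y,\,1)$ for every $y$ with $\mbox{dist}(x_0,\,y)\leq j$. By Lemma \ref{Lem:Harnack-leaves}, $u_T\leq -\lambda^{j+1}T$ on the balls $D(y,\,2)$. These balls cover $D(x_0,\,j+2)$, so the claim follows by induction.

In particular, $D(x_0,\,m+1)\subset\{u_T<0\}$. Proposition \ref{Prop:volume} gives
$$V(m+1)\leq C\,(1+T_0\,\lambda^{-m})^k,$$
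where $C$ and $T_0$ are independent of $m$. Hence $\limsup_m V(m)^{1/m}\leq\lambda^{-k}$. As $\lambda<1$ is arbitrary, the growth is subexponential.

\vspace{1ex}

(ii)\, By (i), there are integers $r_j\to +\infty$ such that $V(r_j+1)/V(r_j)\to 1$. For $r>0$, let $\chi_r:\widetilde{L}\to[0,\,1]$ be a $1$-Lipschitz function equal to $1$ on $D(x_0,\,r)$ and to $0$ outside $D(x_0,\,r+1)$. Define positive currents $R_j$ of bidimension $(k,\,k)$ on $X$ by
$$\langle R_j,\,\varphi\rangle:=\frac{1}{V(r_j)}\int\limits_{\widetilde{L}}\chi_{r_j}\,\pi^\star\varphi.$$
They are supported in the compact set $\overline{L}$, and their masses $\langle R_j,\,\omega^k\rangle$ tend to $1$. For every smooth $(2k-1)$-form $\xi$ on $X$, Stokes's theorem gives
$$|\langle R_j,\,d\xi\rangle|=\frac{1}{V(r_j)}\,\bigg|\int\limits_{\widetilde{L}}d\chi_{r_j}\wedge\pi^\star\xi\bigg|\leq C_\xi\,\frac{V(r_j+1)-V(r_j)}{V(r_j)}\longrightarrow 0.$$
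Thus, any weak limit of the $R_j$ is a closed positive current of mass $1$ supported in $\overline{L}$. It vanishes on every continuous form whose restrictions to the leaves vanish, so it is directed by ${\cal L}$. \hfill $\qed$

\vspace{2ex}

Combining this with the argument of [MP21], we get a hyperbolicity statement free of growth conditions.

\begin{Cor}\label{Cor:d-bounded} Let $X$ be a compact K\"ahler manifold. Suppose that $X$ has a Hermitian metric $\omega_0$ such that $\omega_0^k$ has a bounded primitive on $\widetilde{X}$. Then every non-empty compact lamination of $X$ with $k$-dimensional leaves has a leaf whose universal cover is {\bf not Liouville}.

In particular, a {\bf balanced hyperbolic} K\"ahler manifold of dimension $n$ contains no compact lamination whose leaves are all uniformised by $\C^{n-1}$.
\end{Cor}

\pf The map $\pi:\widetilde{L}\to X$ lifts to $\widetilde{X}$. Hence $\pi^\star\omega_0^k=d\Xi$ for a bounded form $\Xi$ on $\widetilde{L}$. Since $\omega$ and $\omega_0$ are comparable, we get, in the above notation,
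$$V(r)\leq C\int\limits_{\widetilde{L}}\chi_r\,d\Xi=-C\int\limits_{\widetilde{L}}d\chi_r\wedge\Xi\leq C'\,\big(V(r+1)-V(r)\big).$$
So $V(r+1)\geq(1+1/C')\,V(r)$ for all $r>0$, and $\widetilde{L}$ has exponential growth. We conclude by Theorem \ref{The:laminations} (i). \hfill $\qed$

\subsection{Examples}\label{subsection:examples-laminations}

(I)\, {\bf The K\"ahler assumption.} Let $X=\Gamma\backslash SL(2,\,\C)$ be as in \S\ref{subsection:examples-coverings}. The right action of the upper triangular subgroup, which is biholomorphic to $\C^\star\times\C$, defines a non-singular holomorphic foliation of $X$. All its leaves are uniformised by $\C^2$. However, $X$ has a Hermitian metric whose square is $d$-exact [MP21, \S 2.3]. So $X$ carries no non-zero closed positive current of bidimension $(2,\,2)$.

\vspace{2ex}

(II)\, {\bf The lamination assumption.} Let $k\geq 2$ and let $f:\C^k\to\Proj^k$ be a Fatou-Bieberbach map whose image is not dense. A closed positive current of bidimension $(k,\,k)$ on $\Proj^k$ is a constant multiple of $[\Proj^k]$. Hence no such non-zero current is supported in the closure of $f(\C^k)$. Thus, even when the target is projective, Theorem \ref{The:laminations} (ii) does not extend to arbitrary non-degenerate holomorphic maps from $\C^k$.

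\vspace{3ex}

\noindent{\bf References.}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

[BS12]\, D. Burns, N. Sibony --- {\it Limit Currents and Value Distribution of Holomorphic Maps} --- Ann. Inst. Fourier {\bf 62} (2012), 145--176.

[BT82]\, E. Bedford, B. A. Taylor --- {\it A New Capacity for Plurisubharmonic Functions} --- Acta Math. {\bf 149} (1982), 1--40.

[BT87]\, E. Bedford, B. A. Taylor --- {\it Fine Topology, \v{S}ilov Boundary, and $(dd^c)^n$} --- J. Funct. Anal. {\bf 72} (1987), 225--251.

[Cam04]\, F. Campana --- {\it Orbifolds, Special Varieties and Classification Theory} --- Ann. Inst. Fourier {\bf 54} (2004), 499--630.

[Cam11]\, F. Campana --- {\it Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes} --- J. Inst. Math. Jussieu {\bf 10} (2011), 809--934.

[CC00]\, A. Candel, L. Conlon --- {\it Foliations I} --- Graduate Studies in Mathematics {\bf 23}, Amer. Math. Soc. (2000).

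[CCE15]\, F. Campana, B. Claudon, P. Eyssidieux --- {\it Repr\'esentations lin\'eaires des groupes k\"ahl\'eriens: factorisations et conjecture de Shafarevich lin\'eaire} --- Compos. Math. {\bf 151} (2015), 351--376.

[Den25]\, Y. Deng --- {\it Topology, Hyperbolicity, and the Shafarevich Conjecture for Complex Algebraic Varieties} --- arXiv:2512.24458.

[Din01]\, P. Dingoyan --- {\it Monge-Amp\`ere Currents over Pseudoconcave Spaces} --- Math. Ann. {\bf 320} (2001), 211--238.

[DS20]\, T. Delzant, M. Steenbock --- {\it Product Set Growth in Groups and Hyperbolic Geometry} --- J. Topol. {\bf 13} (2020), 1183--1215.

[dTh10]\, H. de Th\'elin --- {\it Ahlfors' Currents in Higher Dimension} --- Ann. Fac. Sci. Toulouse {\bf 19} (2010), 121--133.

[EKPR12]\, P. Eyssidieux, L. Katzarkov, T. Pantev, M. Ramachandran --- {\it Linear Shafarevich Conjecture} --- Ann. of Math. {\bf 176} (2012), 1545--1581.

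[GZ17]\, V. Guedj, A. Zeriahi --- {\it Degenerate Complex Monge-Amp\`ere Equations} --- EMS Tracts in Mathematics {\bf 26} (2017).

[KS97]\, N. Korevaar, R. Schoen --- {\it Global Existence Theorems for Harmonic Maps to Non-locally Compact Spaces} --- Comm. Anal. Geom. {\bf 5} (1997), 333--387.

[LS84]\, T. Lyons, D. Sullivan --- {\it Function Theory, Random Paths and Covering Spaces} --- J. Differential Geom. {\bf 19} (1984), 299--323.

[Mok95]\, N. Mok --- {\it Harmonic Forms with Values in Locally Constant Hilbert Bundles} --- J. Fourier Anal. Appl., Special Issue (1995), 433--453.

[MP21]\, S. Marouani, D. Popovici --- {\it Balanced Hyperbolic and Divisorially Hyperbolic Compact Complex Manifolds} --- arXiv e-print (July 2021).

[NR98]\, T. Napier, M. Ramachandran --- {\it The $L^2$ $\bar\partial$-Method, Weak Lefschetz Theorems, and the Topology of K\"ahler Manifolds} --- J. Amer. Math. Soc. {\bf 11} (1998), 375--396.

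[OAI26a]\, OpenAI --- {\it A Projective Fourfold with Large Fundamental Group and Non-Stein Universal Cover} --- preprint (October 2026), github.com/openai/math.

[OAI26b]\, OpenAI --- {\it The Abelianity Conjecture for Special Compact K\"ahler Manifolds} --- preprint (September 2026), github.com/openai/math.

[Pla75]\, J. F. Plante --- {\it Foliations with Measure Preserving Holonomy} --- Ann. of Math. {\bf 102} (1975), 327--361.

[Pol21]\, P. Polymerakis --- {\it Positive Harmonic Functions on Groups and Covering Spaces} --- Adv. Math. {\bf 379} (2021).

[Tam10]\, L.-F. Tam --- {\it Exhaustion Functions on Complete Manifolds} --- in Recent Advances in Geometric Analysis, Adv. Lect. Math. {\bf 11}, International Press (2010), 211--215.

[VSC92]\, N. Varopoulos, L. Saloff-Coste, T. Coulhon --- {\it Analysis and Geometry on Groups} --- Cambridge Tracts in Mathematics {\bf 100} (1992).

[Yam10]\, K. Yamanoi --- {\it On Fundamental Groups of Algebraic Varieties and Value Distribution Theory} --- Ann. Inst. Fourier {\bf 60} (2010), 551--563.

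}

\end{document}
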